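\documentclass[a4paper,oneside,12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}{Fact}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\slab}{\mathbb{S}_k}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\go}{\rightsquigarrow}
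\newcommand{\ngo}{\not\rightsquigarrow}

\title{Uniform power-law bounds for Bernoulli percolation on slabs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For Bernoulli bond percolation on $\bbZ^2\times\{0,\dots,k\}$, we show that a vertex
lies in a finite cluster of size at least $n$ with probability at most
$Cn^{-\alpha}$, where $C$ and $\alpha>0$ depend neither on the width $k$ nor on the
parameter $p$. Hence the percolation probability is H\"older continuous, uniformly
in $k$, and the critical points of the slabs approach that of $\bbZ^3$ at polynomial
speed. The argument applies in higher dimensions, and to every model with a
sufficiently symmetric projection to a Euclidean space.
\end{abstract}

\section{Introduction}

Once a phase transition is known to be continuous, one would like to know how fast
the order parameter vanishes, and how this speed depends on the graph. For the square
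lattice, continuity follows from the theorems of Harris \cite{Har60} and Kesten
\cite{Kes80}, and power-law bounds from Russo--Seymour--Welsh theory. Duminil-Copin,
Sidoravicius and Tassion \cite{DST16} proved that there is no infinite cluster at
criticality on the non-planar graphs $\bbZ^2\times\{0,\dots,k\}$. Crossing estimates
for these graphs were then obtained in \cite{BS17,NTW17}, and Newman, Tassion and Wu
\cite{NTW17} deduced a polynomial bound on the critical one-arm probability, with an
exponent depending on $k$. For $\bbZ^d$, Kozma and Nitzan \cite{KN24} reduced
continuity to an inequality on finite graphs, which was proved in 2026 (see
\cite{Led26} and the expositions \cite{BR26,Gou26}). Continuity has since been
extended to bond percolation on all quasi-transitive graphs with $p_c<1$
\cite{Ope26}, and another proof for $\bbZ^d$ was found in \cite{WY26}. Very recently,
Feng \cite{Fen26} showed that the critical one-arm probability of $\bbZ^d$ is at most
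$Cn^{-\alpha(d)}$; according to \cite{Fen26}, this is also claimed by Demin
\cite{Dem26}. All these bounds concern one graph at its own critical point.

In this article we give a single power-law bound which holds for all slabs and all
parameters at once.
\medbreak
Fix $d\ge3$ and let $\slab=\bbZ^{d-1}\times\{0,\dots,k\}$, with nearest-neighbor
edges. For $d=3$ this is the slab of \cite{DST16}. We write $\bP_p$ for Bernoulli bond
percolation with parameter $p$, $\calC(x)$ for the cluster of $x$, and $p_c(k)$ for
the critical parameter of $\slab$.

\begin{theorem}\label{thm:main}
There exist $C,\alpha>0$, depending only on $d$, such that for every $k\ge0$,
$p\in[0,1]$, $x\in\slab$ and $n\ge1$, percolation on $\slab$ satisfies
\[
\bP_p\big[n\le|\calC(x)|<\infty\big]\le Cn^{-\alpha}.
\]
The same bound holds on $\bbZ^d$.
\end{theorem}

No bound better than a power of $n$ is possible, since $\alpha\le1/2$ by \cite{AB87}.
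We do not try to optimize the exponent, and the one we get is very small.

Our proof builds on \cite{Fen26}. We use Feng's comparison between a cluster and a
deterministic path (Theorem~\ref{thm:feng} below) as a black box. We also borrow from
that paper the idea of applying a second moment argument along a path, at a scale
where the one-arm probability is almost constant. Three further ingredients give the
uniformity. The first is a resampling device which handles graphs with many orbits of
vertices at a polynomial price. The second is a static renormalization in which $p$
is never changed. The third is to use the resulting estimate twice, in dimension $d$
below the width of the slab and in dimension two above it.

\paragraph{From the slab to $\bbZ^d$.} The authors of \cite{DST16} asked for a
continuous function $f$ with $f(0)=0$ such that the percolation probability of every
slab is at most $f(p-p_c(k))$. The existence of $f$ now follows by compactness from
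the continuity on $\bbZ^3$, but this gives no rate. Theorem~\ref{thm:main} shows that
$f$ can be taken to be a power. Set $\theta_{k,x}(p)=\bP_p[|\calC(x)|=\infty]$ on
$\slab$.

\begin{corollary}\label{cor:holder}
Let $\alpha$ be as in Theorem~\ref{thm:main} and $\beta=\alpha/(1+\alpha)$. There
exists $C=C(d)$ such that for all $k\ge 0$, $x\in\slab$, $p,q\in[0,1]$ and $n\ge1$,
\begin{enumerate}
\item $|\theta_{k,x}(p)-\theta_{k,x}(q)|\le C|p-q|^\beta$, and in particular
$\theta_{k,x}(p)\le C|p-p_c(k)|^\beta$;
\item $\bP_{p_c(k)}[|\calC(x)|\ge n]\le Cn^{-\alpha}$;
\item $0\le p_c(k)-p_c(\bbZ^d)\le C(k+1)^{-\alpha}$.
\end{enumerate}
\end{corollary}

The second item contains the theorem of \cite{DST16} and makes the power law of
\cite{NTW17} uniform in $k$. Letting $k$ tend to infinity, it also gives back the
polynomial decay of \cite{Fen26}. The convergence in the third item is due to Grimmett
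and Marstrand \cite{GM90}. For $d=3$, the best rate that we know of was
$C/\sqrt{\log k}$, proved by Duminil-Copin, Kozma and Tassion \cite{DKT21}.

\paragraph{A generalization.} Theorem~\ref{thm:main} will be derived from a result
which uses very little of the structure of the graph. Let $G=(V,E)$ be a countable
locally finite graph whose edges are open independently with probabilities $(p_e)$,
and call $\bP$ the resulting measure. Fix $D\ge2$, a vertex $o$ and a map
$\phi:V\to\bbR^D$. Let $\Gamma$ be a group acting on $G$ by automorphisms preserving
$(p_e)$, and on $\bbR^D$ by isometries, in such a way that $\phi(gx)=g\phi(x)$. For
$a\in\bbR^D$, set
\[
B(a,r)=\{y\in V:|\phi(y)-a|\le r\},
\]
where $|\cdot|$ is the Euclidean norm, and write $B(x,r)=B(\phi(x),r)$ for $x\in V$.
These sets may be infinite. For $\kappa\in(0,1]$, we say that the model is
\emph{$(D,\kappa)$-symmetric} if the following conditions hold.
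\begin{itemize}
\item[{\bf H1}] $|\phi(x)-\phi(y)|\le1$ for every edge $\{x,y\}$.
\item[{\bf H2}] The linear parts of the elements of $\Gamma$ form a finite group
$\calL$ which acts irreducibly on $\bbR^D$.
\item[{\bf H3}] For every $x\in V$ and $\ell\in\calL$, there is $g\in\Gamma$ with
linear part $\ell$ such that $x$ is joined to $go$ by an open path in $B(x,1)$ with
probability at least $\kappa$.
\end{itemize}
Define $\rad(x)=\sup\{|\phi(y)-\phi(x)|:y\in\calC(x)\}$.

\begin{theorem}\label{thm:general}
For every $D\ge2$, there exist $C_D,\alpha_D>0$ such that in every
$(D,\kappa)$-symmetric model, for every $x\in V$ and $n>0$,
\[
\bP\big[\rad(x)>n,\ |\calC(x)|<\infty\big]\le C_D\,\kappa^{-2}\,n^{-\alpha_D}.
\]
\end{theorem}

Here are some models to which this applies.
\begin{itemize}
\item The product $\bbZ^2\times H$, where $H$ is any locally finite transitive graph,
is $(2,1)$-symmetric for every $p$. Letting $p$ increase to $p_c$, we find that the
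critical cluster reaches horizontal distance larger than $n$ with probability at most
$C_2n^{-\alpha_2}$. Both constants are absolute. In particular, the one-arm exponent
of \cite{Fen26} can be chosen independently of the dimension.
\item If $H$ is finite and connected, but not necessarily transitive, then
$\bbZ^2\times H$ is $(2,p^{|H|})$-symmetric, so the same exponent $\alpha_2$ works.
\item The rotation-invariant models of range $M$ on $\bbZ^2$ considered in
\cite{DST16} are $(2,1)$-symmetric with $\phi(x)=x/M$.
\item After rescaling, a connected periodic lattice in $\bbR^D$ with irreducible point
group is $(D,\kappa)$-symmetric for some $\kappa=\kappa(p)>0$. Examples are the
face-centered cubic, body-centered cubic and diamond lattices.
\end{itemize}

\paragraph{What about other graphs?} One expects a power law at criticality on every
quasi-transitive graph with $p_c<1$. We do not prove this. Without {\bf H2}, large
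clusters could a priori be extremely elongated in one direction, and we have not been
able to exclude it. Also, for $\bbZ^2\times\{0,\dots,k\}^{d-2}$ with $d\ge4$, we obtain
the absolute exponent $\alpha_2$, but with a constant which depends on $k$.

\paragraph{Notation.} Distances between vertices, and diameters of sets of vertices,
are measured after applying $\phi$. Paths and connected sets are those of $G$; they
need not be open. For $X,Y,U\subset V$, we set
\begin{align*}
\{X\lr Y\text{ in }U\}&=\{\text{an open path in $U$ joins $X$ to $Y$}\},\\
\{X\go Y\text{ in }U\}&=\{X\lr Y\text{ in }U\}\cup
\{\text{an infinite open path in $U$ starts in $X$}\}.
\end{align*}
Paths are self-avoiding and may have length zero. We omit ``in $U$'' when $U=V$. The
letters $c$ and $C$ denote positive constants depending only on $D$ (or on $d$), whose
values may change from line to line.

\section{Proof}

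\paragraph{Outline of the proof.} Until the end of Section~\ref{sec:general}, we fix a
$(D,\kappa)$-symmetric model, and set
\[
\pi(r)=\bP[\rad(o)>r]\qquad\text{and}\qquad\lambda=\frac1{100D^2}.
\]
By {\bf H1}, the event $\{\rad(o)>r\}$ depends only on the edges in $B(o,r+1)$. Call a
set $X\subset V$ \emph{$(a,R)$-admissible} if it is finite and connected, meets
$B(a,R)$, and has diameter at least $\lambda R$. Define
\[
u(R)=\sup\ \bP\big[X\ngo B(a,(1-\lambda)R)\text{ in }B(a,3R)\big],
\]
where the supremum is over all $a\in\bbR^D$ and all $(a,R)$-admissible sets $X$. When
$u(R)$ is small, any long connected set can be extended by an open path towards any
prescribed point. The heart of the proof is the following dichotomy.

\begin{proposition}\label{prop:dichotomy}
There exist $\alpha_0\in(0,1/4]$ and $M\ge1$, depending only on $D$, such that for
every $m\ge1$, at least one of the following statements holds:
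\begin{itemize}
\item[{\rm(a)}] $\pi(m)\le\big(M/(\kappa^2m)\big)^{\alpha_0}$;
\item[{\rm(b)}] $u(R)\le C\exp\big(-c(R/m)^c\big)$ for every $R\ge m$.
\end{itemize}
\end{proposition}

\noindent We proceed as follows.
\begin{itemize}
\item If (a) fails, we find one scale $R$ at which $u(R)$ is small. This is our
finite-size criterion, and the only place where {\bf H2} and {\bf H3} enter the proof
of the proposition.
\item We then show that the criterion improves by itself from one scale to the next,
which gives (b). This step relies on a gluing lemma, proved afterwards.
\item Under (a) large clusters are rare, and under (b) they are very likely to be
infinite. This gives Theorem~\ref{thm:general}. To get Theorem~\ref{thm:main}, we
combine it with Proposition~\ref{prop:dichotomy} applied to $\bbZ^d$.
\end{itemize}

\subsection{The finite-size criterion}

\begin{lemma}\label{lem:criterion}
For every $\ep\in(0,1)$, there exist $\alpha_0\in(0,1/4]$ and $M\ge1$, depending only
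on $\ep$ and $D$, with the following property. If $m\ge1$ and
$\pi(m)>(M/(\kappa^2m))^{\alpha_0}$, then $u(R)\le\ep$ for some $R\in[1,2Dm]$.
\end{lemma}

The rest of this subsection proves the lemma. Fix unit vectors $v_1,\dots,v_N$, with
$N=N(D)$, such that every unit vector is within distance $\lambda$ of one of them. Set
$\delta=\ep/3$. Choose successively $L\ge1$, $\alpha_0\in(0,1/4]$ and $M$ such that
\begin{equation}\label{eq:constants}
\frac{160N^2}{\lambda\sqrt L}\le\frac\delta8,\qquad
(eL)^{\alpha_0}-1\le\frac{\delta^N}2,\qquad
\frac{20N}{\lambda\sqrt{M/e}}\le\frac\delta8,
\end{equation}
and $M/e\ge\max\{2L,5/\lambda\}$.

Pick $r\in[1,m]$ at which $t\mapsto t^{\alpha_0}\pi(t)$ is at least $e^{-\alpha_0}$
times its supremum over $[1,m]$. By assumption, this supremum exceeds
$(M/\kappa^2)^{\alpha_0}$. Therefore
\begin{equation}\label{eq:flat}
r\ge\frac M{e\kappa^2},\qquad \pi(r)\ge r^{-1/2},\qquad
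\pi(t)\le\Big(\frac{er}t\Big)^{\alpha_0}\pi(r)\quad\text{for }1\le t\le r.
\end{equation}
Set $s=r/L$ and $R=2Dr$. Note that $s\ge2$ and $\lambda r\ge5$. We will show that
$u(R)\le\ep$.

We begin by finding a local event which almost guarantees a connection in a fixed
direction. Let $\calF$ be the $\sigma$-algebra generated by the edges in $B(o,s+1)$.
For a unit vector $v$, set
\[
\calH_v=\big\{o\lr B(\phi(o)+rv,\lambda R)\text{ in }B(o,2r)\big\}.
\]

\begin{fact}\label{fact:local}
There exist a unit vector $v$ and an increasing event $\calE\in\calF$, contained in
$\{\rad(o)>s\}$, such that $\bP[\calE]\ge\pi(r)/(2N)$ and
$\bP[\calH_v\mid\calF]\ge1-\delta$ on $\calE$.
\end{fact}

\begin{proof}
Define $f_i=\bP[\calH_{v_i}\mid\calF]$ and $f=\bP[\rad(o)\le r\mid\calF]$ by
integrating over the remaining edges, so that each $f_i$ is increasing. An open path
from $o$, stopped when it leaves $B(o,r)$, ends within distance
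$\lambda r+1\le\lambda R$ of one of the points $\phi(o)+rv_i$. Thus $\{\rad(o)>r\}$ is
contained in the union of the $\calH_{v_i}$. The Harris inequality, applied
conditionally on $\calF$, gives
\begin{equation}\label{eq:sqrt}
\prod_{i=1}^N(1-f_i)\le f.
\end{equation}
By \eqref{eq:flat} and \eqref{eq:constants},
\[
\bE\big[f\,\mathbf 1_{\rad(o)>s}\big]=\pi(s)-\pi(r)\le\frac{\delta^N}2\,\pi(r).
\]
Markov's inequality then shows that $\{\rad(o)>s,\ f\le\delta^N\}$ has probability at
least $\pi(r)/2$. On this event, \eqref{eq:sqrt} forces $f_i\ge1-\delta$ for some $i$.
Hence one of the events $\{\rad(o)>s,\ f_i\ge1-\delta\}$ has probability at least
$\pi(r)/(2N)$. We take it as $\calE$, with $v=v_i$.
\end{proof}

Now fix $a\in\bbR^D$, an $(a,R)$-admissible set $X$, and a vertex $x\in X\cap B(a,R)$.

\begin{fact}\label{fact:direction}
There exists $\ell\in\calL$ such that
$|\phi(x)+r\ell v-a|\le\big(1-\frac3{8D^2}\big)R$.
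\end{fact}

\begin{proof}
Write $a-\phi(x)=\rho w$ with $|w|=1$ and $0\le\rho\le R$. Let
$\xi=\langle\ell v,w\rangle$, where $\ell$ is uniform in $\calL$. The mean of $\ell v$
is fixed by $\calL$, and the mean of the orthogonal projection onto $\ell v$ is a
symmetric operator of trace one commuting with $\calL$. By {\bf H2}, the former is zero
and the latter is $1/D$ times the identity. So $\xi$ has mean $0$ and second moment
$1/D$. Averaging the inequality $(\max\xi-\xi)(1+\xi)\ge0$ gives $\max\xi\ge1/D$. For
a maximizing $\ell$,
\[
|\phi(x)+r\ell v-a|^2\le\rho^2-2\rho r/D+r^2\le R^2-3r^2=\Big(1-\frac3{4D^2}\Big)R^2.
\]
For the second inequality, it suffices by convexity to check the cases $\rho=0$ and
$\rho=R$.
\end{proof}

The set $X$ contains a path from $x$ to a vertex at distance at least $\lambda R/2$.
Let $J=\lfloor\lambda R/20\rfloor\ge\lambda r/10$. For $1\le j\le J$, let $x_j$ be the
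first vertex of this path at distance at least $10j$ from $x$. By {\bf H3}, there is
$g_j\in\Gamma$ with linear part $\ell$ such that, writing $y_j=g_jo$, the event
\[
\calA_j=\{x_j\lr y_j\text{ in }B(x_j,1)\}
\]
has probability at least $\kappa$. By {\bf H1}, the distance between $y_i$ and $y_j$ is
at least $7|i-j|$, and each $y_j$ is within distance $\lambda R/2+2\le\lambda R$ of
$x$. Since $3\lambda\le3/(8D^2)$, Fact~\ref{fact:direction} shows that
$B(\phi(y_j)+r\ell v,\lambda R)\subset B(a,(1-\lambda)R)$. Also
$B(y_j,2r)\subset B(a,3R)$. Therefore, for every $j$,
\begin{equation}\label{eq:success}
\calA_j\cap g_j\calH_v\ \subset\ \calB_0:=\{X\lr B(a,(1-\lambda)R)\text{ in }B(a,3R)\}.
\end{equation}

We would like to count the indices $j$ for which both $\calA_j$ and $g_j\calE$ occur.
These two events are correlated, and a direct second moment computation loses a power
of $\kappa$ in every term. We remove the correlation by discarding some open edges.

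Let $\omega$ be the configuration. By the Harris inequality, the law of $\omega$ in
$B(x_j,1)$ given $\calA_j$ stochastically dominates its unconditioned law. By
Strassen's theorem \cite{Str65}, we can therefore define on $\calA_j$ a configuration
$\omega^j\le\omega$ with the following properties:
\begin{itemize}
\item it coincides with $\omega$ on the edges which are not in $B(x_j,1)$;
\item in $B(x_j,1)$, it is a function of the restriction of $\omega$ to $B(x_j,1)$ and
of an auxiliary uniform variable $\zeta_j$;
\item given $\calA_j$, its law is $\bP$.
\end{itemize}
The variables $\zeta_j$ are independent of each other and of $\omega$. Set
\[
Z_j=\frac{\mathbf 1\{\omega\in\calA_j,\ \omega^j\in g_j\calE\}}{\bP[\calA_j]\,\bP[\calE]}
\qquad\text{and}\qquad Z=\frac1J\sum_{j=1}^JZ_j,
\]
so that $\bE[Z_j]=\bE[Z]=1$.

\begin{fact}\label{fact:variance}
The variance of $Z$ is at most $\delta/4$.
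\end{fact}

\begin{proof}
First, $\bE[Z_j^2]\le2N/(\kappa\pi(r))\le2N\sqrt r/\kappa$. Next, let $h=|i-j|\ge1$.
The variable $Z_j$ depends only on $\zeta_j$ and on the edges in $B(y_j,s+1)$. If
$h>s/2$, then $7h>2(s+1)$, so $Z_i$ and $Z_j$ are independent.

Suppose that $h\le s/2$. If $Z_j>0$, then $\calA_j$ occurs and $\rad(y_j)>2h$ in
$\omega^j$. This last pair of conditions has probability $\bP[\calA_j]\pi(2h)$, and
depends only on $\zeta_j$ and on the edges in $B(y_j,2h+1)$. The same holds for $i$,
and the two balls are disjoint because $7h>4h+2$. Using \eqref{eq:flat} and
$\alpha_0\le1/4$, we get
\[
\bE[Z_iZ_j]\le\Big(\frac{\pi(2h)}{\bP[\calE]}\Big)^2\le4N^2\Big(\frac{er}{2h}\Big)^{1/2}.
\]
Since $\sum_{1\le h\le s/2}(er/2h)^{1/2}\le\sqrt{ers}\le2r/\sqrt L$, we obtain
\[
\operatorname{Var}(Z)\le\frac{10}{\lambda r}
\Big(\frac{2N\sqrt r}\kappa+\frac{16N^2r}{\sqrt L}\Big)
=\frac{20N}{\lambda\kappa\sqrt r}+\frac{160N^2}{\lambda\sqrt L}.
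\]
We conclude with \eqref{eq:constants}, as $\kappa\sqrt r\ge\sqrt{M/e}$.
\end{proof}

\begin{proof}[End of the proof of Lemma~\ref{lem:criterion}]
Since $\calE$ is increasing and $\omega^j\le\omega$, the inequality $Z_j>0$ implies
that $\omega\in\calA_j\cap g_j\calE$. Condition on $\zeta_j$ and on the edges in
$B(y_j,s+1)$. Fact~\ref{fact:local} and \eqref{eq:success} give
$\bE[Z_j\mathbf 1_{\calB_0^c}]\le\delta$. Thus
\[
\bP[\calB_0^c]\le2\,\bE[Z\mathbf 1_{\calB_0^c}]+\bP[Z<1/2]
\le2\delta+4\operatorname{Var}(Z)\le\ep.
\]
As $a$ and $X$ were arbitrary, $u(R)\le\ep$.
\end{proof}

\subsection{The renormalization step}

To iterate the criterion, we must be able to continue an open connection from the place
where it arrives. The next lemma allows us to treat this connection as if it were a
deterministic path. Its proof is postponed to Section~\ref{sec:gluing}.

\begin{lemma}[Gluing Lemma]\label{lem:gluing}
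Let $X,A,T,U\subset V$ with $X$ finite. Then
\[
\bP\big[X\lr A\text{ in }U,\ X\ngo T\text{ in }U\big]
\le\sup_\gamma\ \bP\big[X\cup\gamma\ngo T\text{ in }U\big]^{1/3},
\]
where the supremum is over all finite paths $\gamma$ from $X$ to $A$ in $U$.
\end{lemma}

Let $X$ be a finite connected set. A \emph{chain for $X$} is a sequence
$(a_i,R_i)_{0\le i\le I}$ in $\bbR^D\times(0,\infty)$ such that $a_0\in\phi(X)$ and
\begin{itemize}
\item[{\bf C1}] $R_{i-1}\le R_i$ and $|a_i-a_{i-1}|\le\lambda R_{i-1}$, for
$1\le i\le I$;
\item[{\bf C2}] $\diam X\ge\lambda R_i$ or $|a_i-a_0|\ge2R_i$, for $0\le i\le I$.
\end{itemize}

\begin{lemma}\label{lem:chain}
If $(a_i,R_i)_{0\le i\le I}$ is a chain for $X$, and $U$ contains all the sets
$B(a_i,3R_i)$, then
\[
\bP\big[X\ngo B(a_I,R_I)\text{ in }U\big]\le\sum_{i=0}^Iu(R_i)^{1/3}.
\]
\end{lemma}

\begin{proof}
Let $T_i=B(a_i,(1-\lambda)R_i)$. All connections below are in $U$. The set $X$ is
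$(a_0,R_0)$-admissible, so $\bP[X\ngo T_0]\le u(R_0)$. Let $i\ge1$, and let $\gamma$ be
a path from $X$ to $T_{i-1}$. The set $X\cup\gamma$ is connected. By {\bf C1} it meets
$B(a_i,R_i)$, and then by {\bf C2} its diameter is at least $\lambda R_i$. It is
therefore $(a_i,R_i)$-admissible, and Lemma~\ref{lem:gluing} yields
\[
\bP[X\lr T_{i-1},\ X\ngo T_i]\le u(R_i)^{1/3}.
\]
If $X\ngo T_I$, then either $X\ngo T_0$ or one of these $I$ events occurs.
\end{proof}

The cube root weakens the estimate. We make up for this by using six disjoint chains.
Amplification through disjoint tubes is a familiar device; see for instance
\cite{CMT24,EH23}, where it is combined with sprinkling.

\begin{lemma}\label{lem:renormalization}
Let $K=144/\lambda$ and $Q=(K^2/\lambda)^6$. If $R\ge1$ and $KR\le R'\le K^2R$, then
$u(R')\le Q\,u(R)^2$.
\end{lemma}

\begin{proof}
Let $X$ be $(a,R')$-admissible and $x\in X\cap B(a,R')$. Take a path in $X$ from $x$,
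stopped at its first vertex $x'$ at distance at least $\lambda R'/2$ from $x$. Write
$a-\phi(x)=\rho w$ with $|w|=1$ and $0\le\rho\le R'$, and let $w'$ be a unit vector
orthogonal to $w$. The two vectors $(w\pm w')/\sqrt2$ are orthonormal. Hence one of
them, say $v$, is such that the component of $\phi(x')-\phi(x)$ orthogonal to $v$ has
length at least $\lambda R'/(2\sqrt2)\ge48R$. Let $\nu$ be the unit vector in the
direction of this component.

For $1\le j\le6$, let $x_j$ be the first vertex of the path with
$\langle\phi(x_j)-\phi(x),\nu\rangle\ge8jR$, and set
\[
U_j=\big\{y\in B(a,3R'):|\langle\phi(y)-\phi(x_j),\nu\rangle|\le3R\big\}.
\]
By {\bf H1}, these six sets are disjoint. Consider the chain of constant radius $R$
which runs along the segment from $\phi(x_j)$ to $b_j=\phi(x_j)+R'v/4$, in
$\lceil R'/(4\lambda R)\rceil\le K^2/\lambda-1$ equal steps. It is a chain for $X$, and
all its sets $B(a_i,3R)$ lie in $U_j$. Lemma~\ref{lem:chain} gives
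\[
\bP\big[X\ngo B(b_j,R)\text{ in }U_j\big]\le\frac{K^2}\lambda\,u(R)^{1/3},
\]
and these six events are independent. Finally, since $\langle v,w\rangle=1/\sqrt2$,
\[
|\phi(x)+R'v/4-a|^2=\rho^2-\frac{\rho R'}{2\sqrt2}+\frac{R'^2}{16}\le(0.85R')^2.
\]
As $|\phi(x_j)-\phi(x)|+R\le\lambda R'/2+1+R\le0.05R'$, each $B(b_j,R)$ is contained in
$B(a,(1-\lambda)R')$. So $X\ngo B(a,(1-\lambda)R')$ in $B(a,3R')$ only if all six
events occur.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dichotomy}]
Take $\alpha_0$ and $M$ from Lemma~\ref{lem:criterion} with $\ep=1/(eQ)$. If (a) fails,
there is $R_0\in[1,2Dm]$ with $Qu(R_0)\le1/e$. By Lemma~\ref{lem:renormalization} and
induction on $j\ge1$, we have $Qu(R)\le\exp(-2^j)$ for all
$R\in[K^jR_0,K^{j+1}R_0]$. This gives (b) for $R\ge2DKm$. For smaller $R$, it is
enough to increase $C$.
\end{proof}

\subsection{The proof of Lemma~\ref{lem:gluing} (the gluing lemma)}\label{sec:gluing}

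The lemma is an infinite-volume form of the following inequality.

\begin{theorem}[Feng {\cite[Theorem 2]{Fen26}}]\label{thm:feng}
Consider independent bond percolation with arbitrary edge probabilities on a finite
graph, possibly with parallel edges. Let $z$ be a vertex, and let $A$ and $T$ be sets
of vertices with $z\notin A$ and $\bP[z\lr A]>0$. Then
\[
\bP[z\nlr T\mid z\lr A]\le\max_\gamma\ \bP[\gamma\nlr T]^{1/3},
\]
where $\gamma$ ranges over the self-avoiding paths which start at $z$ and end at their
first visit to $A$, viewed as sets of vertices.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:gluing}]
Passing to the subgraph induced by $U$, and intersecting $X$, $A$ and $T$ with $U$, we
may assume that $U=V$. The claim is clear if $X$ is empty. It is also clear if $X$
meets $A$, by taking $\gamma$ of length zero. In the remaining case, let $\eta$ be the
right-hand side of the desired inequality.

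Let $W\supset X$ be finite. Define $T_W$ to be the set of vertices of $W$ which belong
to $T$ or have a neighbor outside $W$. For any path $\gamma$ in $W$, the event
$X\cup\gamma\go T$ implies that $X\cup\gamma\lr T_W$ in $W$. Apply
Theorem~\ref{thm:feng} to the graph induced by $W$, with $X$ contracted to a single
vertex. We get
\[
\bP\big[X\lr A\text{ in }W,\ X\nlr T_W\text{ in }W\big]\le\eta.
\]
If $X\lr A$ and $X\ngo T$, then by local finiteness the union of the clusters meeting
$X$ is finite. The event above then occurs as soon as $W$ contains this union and its
neighbors. We conclude by Fatou's lemma, letting $W$ increase to $V$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:general}}\label{sec:general}

We will use chains whose radii grow along a cone. Let $X$ be a finite connected set of
diameter at least $t$, let $a_0\in\phi(X)$, and let $w\in\bbR^D$ satisfy
$5\le|w|\le10$. Set
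\begin{equation}\label{eq:cone}
R_i=t(1+\lambda/10)^i\qquad\text{and}\qquad a_i=a_0+(R_i-t)w.
\end{equation}
Condition {\bf C1} clearly holds. So does {\bf C2}: if $R_i\le2t$ then
$\diam X\ge\lambda R_i$, and otherwise $|a_i-a_0|\ge5R_i/2$. Moreover, if (b) holds and
$t\ge m$, then
\begin{equation}\label{eq:conesum}
\sum_{i\ge0}u(R_i)^{1/3}\le C\sum_{i\ge 0}\frac m{R_i}\le\frac{Cm}t.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We may assume that $n\ge4$. Apply Proposition~\ref{prop:dichotomy} with $m=\sqrt n$.

Suppose that (a) holds. If $\rad(x)>n$ and $x\lr go$ in $B(x,1)$, then
$\rad(go)>n-1\ge m$. By {\bf H3} and the Harris inequality,
\[
\bP[\rad(x)>n]\le\pi(m)/\kappa\le C\kappa^{-2}n^{-\alpha_0/2}.
\]

Suppose that (b) holds. Let $\gamma$ be a path from $x$ to $V\setminus B(x,n)$, and use
the chain \eqref{eq:cone} with $X=\gamma$ and $t=n$. If all the clusters meeting
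$\gamma$ are finite, then $\gamma\ngo B(a_I,R_I)$ for every large $I$. By
Lemma~\ref{lem:chain} and \eqref{eq:conesum}, this has probability at most $Cn^{-1/2}$.
Now Lemma~\ref{lem:gluing}, with $X=\{x\}$, $A=V\setminus B(x,n)$ and $T=\emptyset$,
gives
\[
\bP\big[\rad(x)>n,\ |\calC(x)|<\infty\big]\le Cn^{-1/6}.
\]
The theorem follows, with $\alpha_D=\alpha_0/2\le1/8$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}}

From now on, $p_c=p_c(\bbZ^d)$, and $\rad(x)$ denotes the Euclidean radius of
$\calC(x)$ in $\bbR^d$, unless stated otherwise. We call $x_d$ the \emph{height} of
$x$. A ball of radius $r\ge1$ contains at most $(3r)^d$ vertices, so it suffices to
prove that on $\slab$ and on $\bbZ^d$,
\begin{equation}\label{eq:goal}
\bP_p[n<\rad(x)<\infty]\le Cn^{-c}\qquad\text{for all large }n,
\end{equation}
where ``large'' depends only on $d$.

The lattice $\bbZ^d$ is $(d,1)$-symmetric, with $\phi$ the identity, so
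Theorem~\ref{thm:general} gives \eqref{eq:goal} for $\bbZ^d$. If $p<p_c$, the clusters
of $\bbZ^d$ are finite and contain those of $\slab$, so \eqref{eq:goal} also holds for
$\slab$. \emph{We therefore assume that $p\ge p_c$.} In particular $p\ge1/(2d)$.

\begin{fact}\label{fact:climb}
For every integer $j\ge0$, there is $z\in\bbZ^d$ of height $j$ such that
\[
\bP_p\big[0\lr z\text{ in }[-2j,2j]^{d-1}\times[0,2j]\big]\ge c\,(j+1)^{1-d}.
\]
\end{fact}

\begin{proof}
Let $\Lambda_j=[-j,j]^d$. For $p\ge p_c$, it is classical \cite{Ham57,DT16} that
\[
p\sum_{y\in\Lambda_j}\ \sum_{y'\notin\Lambda_j,\ y'\sim y}\bP_p[0\lr y\text{ in }\Lambda_j]\ge1.
\]
So some vertex $y$ on the boundary of $\Lambda_j$ is joined to $0$ in $\Lambda_j$ with
probability at least $c(j+1)^{1-d}$. By symmetry, we may assume that $y_d=-j$.
Translate by $z=-y$.
\end{proof}

\paragraph{Scales much larger than the width.} We view $\slab$ as a planar model, with
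$\phi(x)=(x_1,x_2)/(2k+2)$. Let $\Gamma$ be generated by the translations of
$\bbZ^{d-1}$ and the quarter turn in the first two coordinates. Let $o$ be a vertex of
height $h_0=\lfloor k/2\rfloor$. Every vertex of height $h_0$ can be written $go$, with
any prescribed linear part for $g$.

If $x_d\le h_0$, Fact~\ref{fact:climb} with $j=h_0-x_d$ joins $x$ to a given vertex of
height $h_0$, inside $\slab$ and inside $B(x,1)$. If $x_d>h_0$, we open the edge below
$x$, and use the reflected statement with $j=x_d-1-h_0$. Thus $\slab$ is
$(2,\kappa)$-symmetric with $\kappa=c(k+1)^{1-d}$.

If $n\ge\sqrt d\,k$, a cluster of Euclidean radius larger than $n$ extends to distance
more than $n/\sqrt d$ along one of the first $d-1$ coordinates, and these play
symmetric roles. Theorem~\ref{thm:general} therefore gives
\[
\bP_p[n<\rad(x)<\infty]\le C(k+1)^{2d}\,n^{-\alpha_2}.
\]
Set $b=4d/\alpha_2$ and $n_k=(k+1)^b$. We deduce that
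\begin{equation}\label{eq:large}
\bP_p[n<\rad(x)<\infty]\le Cn^{-\alpha_2/2}\qquad\text{for }n\ge n_k.
\end{equation}

\paragraph{The remaining scales.} Let $n<n_k$ be large, so that $k$ is large too. Set
\[
m=n^{1/(4b)},\qquad t=m^2,\qquad h=\lceil5t\rceil.
\]
Then $m^4<k+1$. In particular, $t\le k/16$ and $2h\le k$. Apply
Proposition~\ref{prop:dichotomy} to $\bbZ^d$, viewed as a $(d,1)$-symmetric model. If
(a) holds, then $\bP_p[\rad(x)>n]\le\pi(m)\le Cn^{-c}$, and we are done. We may thus
assume that (b) holds in $\bbZ^d$. We will show that a cluster of $\slab$ which reaches
distance $n$ is then very likely to reach distance $n_k$. Define
\[
A=\{y\in\slab:h\le y_d\le k-h\}\qquad\text{and}\qquad T=\{y\in\slab:|y-x|>n_k\}.
\]

\begin{fact}\label{fact:bulk}
If $Y\subset\slab$ is finite, connected, meets $A$ and has diameter at least $t$, then
$\bP_p[Y\ngo T\text{ in }\slab]\le C/m$.
\end{fact}

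\begin{proof}
Let $y\in Y\cap A$. We may assume that $y\notin T$ and, by reflection, that
$y_d\le k/2$. Let $e_1,\dots,e_d$ be the canonical basis. Follow the chain
\eqref{eq:cone} with $a_0=y$ and $w=5(e_1+e_d)$, as long as $R_i\le k/16$. The height
of $a_i$ lies between $5R_i$ and $k/2+5R_i\le k-3R_i$, so $B(a_i,3R_i)\subset\slab$.

The last radius $R_*$ is at least $k/32$. Continue in the direction $e_1$, with
constant radius $R_*$ and steps of length $\lambda R_*$. Conditions {\bf C1} and
{\bf C2} still hold, and the sets $B(a_i,3R_*)$ stay in $\slab$. After at most $Cn_k$
steps, $B(a_i,R_*)\subset T$. By (b), we have $u(R_*)^{1/3}\le C(m/k)^{2b}$.
Lemma~\ref{lem:chain}, applied in $\bbZ^d$ with $U=\slab$, and \eqref{eq:conesum} give
\[
\bP_p[Y\ngo T\text{ in }\slab]\le\frac{Cm}t+Cn_k\Big(\frac mk\Big)^{2b}
\le\frac Cm+Ck^{-b/2}\le\frac Cm.\qedhere
\]
\end{proof}

All connections are now in $\slab$. Let $\gamma$ be a path of diameter at least $n$. If
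$\gamma$ does not meet $A$, all its vertices are within distance $h$ of the top or of
the bottom of the slab. Choose $cn/h$ of them at mutual $\ell^\infty$-distance larger
than $4h$. By Fact~\ref{fact:climb} or its reflection, with $j\le h$, each of them is
connected to $A$ with probability at least $ch^{1-d}$, and we may use disjoint boxes
for these connections. Since $n=t^{2b}$ and $b\ge4d$, we get in all cases
\[
\bP_p[\gamma\nlr A]\le\exp(-cnh^{-d})\le C/m.
\]
If $\gamma'$ is a path from $\gamma$ to $A$, then Fact~\ref{fact:bulk} applies to
$\gamma\cup\gamma'$. Lemma~\ref{lem:gluing} thus shows that
\[
\bP_p[\gamma\ngo T]\le\bP_p[\gamma\nlr A]+(C/m)^{1/3}\le Cm^{-1/3}.
\]
We apply Lemma~\ref{lem:gluing} once more, to the paths from $x$ to distance larger
than $n$, and obtain
\[
\bP_p[n<\rad(x)\le n_k]\le Cm^{-1/9}.
\]
Adding \eqref{eq:large} at the scale $n_k>n$ gives \eqref{eq:goal}, which concludes the
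proof of Theorem~\ref{thm:main}.\qed

\subsection{The proof of Corollary~\ref{cor:holder}}

\begin{proof}
Let $p<q$, and couple the two parameters using independent uniform labels on the edges.
Explore the cluster of $x$ at parameter $q$, one edge at a time, stopping if $n$
vertices have been found. At most $2dn$ edges are examined. The exploration at
parameter $p$ is identical, unless one of their labels lies in $(p,q]$. Hence
\[
\bP_q[|\calC(x)|\ge n]-\bP_p[|\calC(x)|\ge n]\le2dn(q-p).
\]
Together with Theorem~\ref{thm:main}, this gives
\[
0\le\theta_{k,x}(q)-\theta_{k,x}(p)\le2dn(q-p)+Cn^{-\alpha}.
\]
The choice $n=\lceil(q-p)^{-1/(1+\alpha)}\rceil$ proves the H\"older bound. Since
$\theta_{k,x}$ vanishes on $[0,p_c(k))$, it vanishes at $p_c(k)$. This completes the
first item, and the second one then follows from Theorem~\ref{thm:main}.

For the third item, we may assume that $k\ge2$. Let $n=\lfloor k/2\rfloor$, let $x$
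have height $n$, and let $p=p_c(k)\ge p_c$. The event $\{|\calC(x)|\ge n\}$ depends
only on the edges within graph distance $n-1$ of $x$. It therefore has the same
probability in $\slab$ and in $\bbZ^d$. By the second item, the percolation probability
$\theta(p)$ of $\bbZ^d$ is at most $Cn^{-\alpha}$. On the other hand, the mean-field
bound \cite{AB87,DT16} gives $\theta(p)\ge p-p_c$.
\end{proof}

\begin{thebibliography}{NTW17}

\bibitem[AB87]{AB87} M.~Aizenman and D.~J. Barsky. Sharpness of the phase transition in
percolation models. \emph{Comm. Math. Phys.} 108 (1987).

\bibitem[BR26]{BR26} A.~Blanc-Renaudie. Notes on Kozma and Nitzan's proof of
$\theta(p_c)=0$. arXiv:2610.10502.

\bibitem[BS17]{BS17} D.~Basu and A.~Sapozhnikov. Crossing probabilities for critical
Bernoulli percolation on slabs. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 53
(2017).

\bibitem[CMT24]{CMT24} D.~Contreras, S.~Martineau and V.~Tassion. Supercritical
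percolation on graphs of polynomial growth. \emph{Duke Math. J.} 173 (2024).

\bibitem[Dem26]{Dem26} Demin. Preprint posted on Zenodo, 13 December 2026, as reported
in \cite{Fen26}.

\bibitem[DKT21]{DKT21} H.~Duminil-Copin, G.~Kozma and V.~Tassion. Upper bounds on the
percolation correlation length. In \emph{In and Out of Equilibrium 3}, Birkh\"auser,
2021.

\bibitem[DST16]{DST16} H.~Duminil-Copin, V.~Sidoravicius and V.~Tassion. Absence of
infinite cluster for critical Bernoulli percolation on slabs. \emph{Comm. Pure Appl.
Math.} 69 (2016).

\bibitem[DT16]{DT16} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of
the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math.
Phys.} 343 (2016).

\bibitem[EH23]{EH23} P.~Easo and T.~Hutchcroft. The critical percolation probability is
local. Preprint, 2023.

\bibitem[Fen26]{Fen26} Y.~Feng. Polynomial decay of the one-arm probability for critical
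percolation in dimensions three and higher. arXiv:2612.24674.

\bibitem[GM90]{GM90} G.~R. Grimmett and J.~M. Marstrand. The supercritical phase of
percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430 (1990).

\bibitem[Gou26]{Gou26} J.-B. Gou\'er\'e. On the proof of the Kozma--Nitzan conjecture.
arXiv:2610.30063.

\bibitem[Ham57]{Ham57} J.~M. Hammersley. Percolation processes: lower bounds for the
critical probability. \emph{Ann. Math. Statist.} 28 (1957).

\bibitem[Har60]{Har60} T.~E. Harris. A lower bound for the critical probability in a
certain percolation process. \emph{Proc. Cambridge Philos. Soc.} 56 (1960).

\bibitem[Kes80]{Kes80} H.~Kesten. The critical probability of bond percolation on the
square lattice equals $1/2$. \emph{Comm. Math. Phys.} 74 (1980).

\bibitem[KN24]{KN24} G.~Kozma and S.~Nitzan. A reduction of the $\theta(p_c)=0$ problem
to a conjectured inequality. arXiv:2401.12397.

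\bibitem[Led26]{Led26} J.~Leder. $\theta(p_c)=0$ for Bernoulli bond percolation on
$\bbZ^d$ in all dimensions $d\ge2$. Lean 4 formalization produced by Anthropic's Claude,
2026.

\bibitem[NTW17]{NTW17} C.~M. Newman, V.~Tassion and W.~Wu. Critical percolation and the
minimal spanning tree in slabs. \emph{Comm. Pure Appl. Math.} 70 (2017).

\bibitem[Ope26]{Ope26} OpenAI. No percolation at criticality on quasi-transitive graphs.
Preprint, September 2026.

\bibitem[Str65]{Str65} V.~Strassen. The existence of probability measures with given
marginals. \emph{Ann. Math. Statist.} 36 (1965).

\bibitem[WY26]{WY26} W.~Wu and S.~Yang. A new proof for $\theta(p_c)=0$.
arXiv:2612.32129.

\end{thebibliography}

\providecommand{\calB}{\mathcal{B}}
\end{document}
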